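\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ini}{in}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\at}[1]{\langle #1\rangle}

\title[Hilbert's tenth problem in two unknowns]{Hilbert's tenth problem in two unknowns over finitely generated domains of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finitely generated integrally closed domain of positive characteristic, we give an algorithm which decides whether an arbitrary affine curve has an integral point, decides whether it has finitely many, and lists them if so. Hence Hilbert's tenth problem in two unknowns is decidable over such a domain, and in particular over $\F_q[t_1,\ldots,t_n]$. In every positive characteristic we also construct a finitely generated domain, not integrally closed, over which the same problem is undecidable.
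\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $R$ be a finitely generated integral domain of characteristic $p>0$, given by generators and relations over $\F_p$, and let $K$ be its field of fractions. For a closed subscheme $X$ of the affine space $\mathbb A^r_K$, put $X(R)=X(K)\cap R^r$. Hilbert's tenth problem over $R$ asks for an algorithm deciding whether $X(R)$ is empty. By a theorem of Denef \cite{Den}, there is none for $R=\F_q[t]$.

This paper deals with the case $\dim X\leq 1$, which covers all nontrivial systems of equations in two unknowns. Over $\Z$ this is a classical question; see \cite{Roj,Pal}. In characteristic $p$, several kinds of curves have been treated. Mason \cite{Mas} gave effective methods for unit, Thue and hyperelliptic equations over function fields in one variable. Over the same fields, Szpiro \cite{Szp} made Samuel's finiteness theorem \cite{Sam} effective for smooth non-isotrivial curves of genus at least two. Derksen and Masser \cite{DM} solved linear equations in finitely generated multiplicative groups, and Bell, Ghioca and Moosa \cite{BGM} made the isotrivial Mordell--Lang theorem effective. Voloch \cite{Vol1} and Jeong \cite{Jeo} proved that regular non-smooth curves over global function fields have finitely many rational points.

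For smooth curves over a global function field, these works supply much of what an algorithm needs. To our knowledge, however, no algorithm covering all curves has been given, even for $R=\F_q[t]$, and in higher transcendence degree only special equations have been solved. The latter is also the scope of the characteristic zero theory in \cite{EG}. A height bound cannot be the whole answer, since for odd $p$ the curve $(t^3-t)y^2=x^3-x$ has a point over $\F_p[t]$ with $x=t^{p^m}$ for every $m$. Moreover, the Frobenius map of an isotrivial curve need not preserve integrality \cite{Con}. We prove the following.

\begin{thm}\label{main}
There is an algorithm which, given a finitely generated integrally closed domain $R$ of characteristic $p>0$ and a closed subscheme $X\subset\mathbb A^r_K$ with $\dim X\leq1$, decides whether $X(R)$ is finite, and lists its elements if it is. In particular, it decides whether $X(R)$ is empty.
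\end{thm}

The proof has two parts. Section \ref{zero} treats the affine line and the forms of the multiplicative group. Section \ref{descent} treats all other curves by a single descent from $K$ to $K^p$, and rests on Lemmas \ref{height}, \ref{ample} and \ref{sums}, whose proofs are in Section \ref{key}. Each derivation of $K$ gives a vector bundle of rank two on the curve. If one of these bundles is positive enough, the integral points have bounded height. Otherwise the curve descends to $K^p$, and so do all but finitely many of its integral points. The use of such a bundle goes back to Grauert \cite{Gra}; see also \cite{Szp,MD}. The descent is in the manner of \cite{Sam,Vol2}. We form the bundle on an arbitrary regular curve, where a failure of smoothness turns out to be one more source of positivity.

\begin{cor}\label{two}
Let $R$ be a finitely generated domain of characteristic $p>0$ which is integrally closed or has Krull dimension one. Then the solvability in $R$ of systems of polynomial equations in two unknowns is decidable.
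\end{cor}

The hypothesis on $R$ cannot be dropped.

\begin{thm}\label{undec}
For every prime $p$ there is a finitely generated subring $R\subset\F_p[s,t]$ for which no algorithm decides, given $f\in R[x,y]$, whether $f$ has a zero in $R^2$.
\end{thm}

The descent also applies to rational points, although it says nothing about those on smooth projective curves of genus at most one.

\begin{cor}\label{rational}
Let $C$ be a regular, projective, geometrically integral curve over a finitely generated field $K$ of characteristic $p$. Suppose that $C$ is not smooth, or that it is smooth, non-isotrivial and of genus at least two. Then $C(K)$ is finite and can be computed.
\end{cor}

Theorem \ref{undec} and both corollaries are proved at the end of Section \ref{descent}.

\section{Preliminaries}\label{pre}

\subsection{}\label{conv}
We use freely the standard algorithms for finitely generated rings and fields over $\F_p$. These are factorization of polynomials, solution of linear systems, primary decomposition, normalization, and the computation of sections of coherent sheaves on projective schemes; see \cite{Sei,SS}. If an object is known to exist, is described by finitely many data, and can be recognized by these algorithms, then it can be found by exhaustive search. To \emph{determine} a set will mean to decide whether it is finite and to list it if so. We assume that $K$ has transcendence degree $n\geq1$, the other case being trivial.

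A \emph{prime divisor} of $K$ is the normalized valuation $v$ attached to a height one prime of a finitely generated integrally closed domain with fraction field $K$. We write $O_v$ for its valuation ring, $m_v$ for the maximal ideal and $\kappa_v$ for the residue field, which is finitely generated. Put $U_v^0=O_v^*$ and $U_v^j=1+m_v^j$ for $j\geq1$. If $R$ is integrally closed and $\Omega_R$ is the set of its height one primes, then $R=\bigcap_{v\in\Omega_R}O_v$.

\subsection{}\label{heights}
Fix a separating transcendence basis $t_1,\ldots,t_n$ of $K/\F_p$ and put $\delta_i=\partial/\partial t_i$. The common kernel of the $\delta_i$ is $K^p$. Let $B$ be the normalization of $\PP^n_{\F_p}$ in $K$, and let $\Omega_K$ be the set of prime divisors on $B$. For $v\in\Omega_K$, let $\deg v$ be its degree with respect to the pull-back of $\cO(1)$, and set
$$
|\alpha|_v=e^{-v(\alpha)\deg v},\qquad h(\alpha)=\sum_{v\in\Omega_K}\log\max(1,|\alpha|_v).
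$$
The product formula $\prod_v|\alpha|_v=1$ holds for $\alpha\in K^*$. Each coefficient of the characteristic polynomial of $\alpha$ over $\F_p(t_1,\ldots,t_n)$ has a polar divisor of degree at most $h(\alpha)$ on $\PP^n$. Hence the elements of $K$ of bounded height form a finite computable set. The elements without poles form the \emph{constant field} of $K$, which is finite and equals $\bigcap_mK^{p^m}$.

For finite $S\subset\Omega_K$, let $O_S$ be the intersection of the $O_v$ with $v\in\Omega_K\setminus S$. It is integrally closed, and it contains any given finitely generated subring of $K$ once $S$ is large enough.

\begin{lemma}\label{der}
Let $\delta$ be one of the $\delta_i$. One can compute numbers $c_v\geq1$, for $v\in\Omega_K$, all but finitely many equal to $1$, such that
$$
|\delta\alpha|_v\leq c_v\quad(\alpha\in O_v),\qquad\quad
|\delta\alpha/\alpha|_v\leq c_ve^{\deg v}\quad(\alpha\in K^*).
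$$
\end{lemma}
\begin{proof}
Cover $B$ by finitely many affine open sets, and let the $b_j$ be generators of their coordinate rings. Each $O_v$ is a localization of one of these rings, so $\delta O_v\subset\sum_jO_v\,\delta b_j$. Take $c_v=\max(1,\max_j|\delta b_j|_v)$. For the second inequality, write $\alpha=\pi^ku$ with $\pi$ a uniformizer and $u\in O_v^*$, so that $\delta\alpha/\alpha=k\,\delta\pi/\pi+\delta u/u$.
\end{proof}

\subsection{}\label{mult}
We need two facts about multiplicative groups.

\begin{lemma}\label{rel}
Let $G\subset K^*$ be a subgroup given by finitely many generators, and let $b\in K^*$. Let $W$ be either the trivial group or $U_v^j$ for a prime divisor $v$. One can compute generators of $G\cap W$, decide whether $G\cap bW$ is empty, and find an element of it if it is not.
\end{lemma}
\begin{proof}
After adjoining $b$ to the generators, it suffices to compute the kernel of a given homomorphism $\Z^k\to K^*/W$. For $W=1$, taking divisors on $B$ gives the sublattice mapping into the constant field, and that field is finite. For $W=U_v^0$, use $v$. For $W=U_v^1$, apply next the case $W=1$ to the field $\kappa_v$. Finally $U_v^1/U_v^j$ is killed by $p^j$, so passing from $U_v^1$ to $U_v^j$ requires finitely many tests.
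\end{proof}

\begin{lemma}\label{units}
For finite $S\subset\Omega_K$, one can compute generators of $O_S^*$.
\end{lemma}
\begin{proof}
By de Jong's theorem \cite{dJ}, there is a smooth integral projective $\F_p$-scheme $B'$ with a generically finite surjection to $B$. We find one by search. Let $K'$ be its function field, and let $Z_1,\ldots,Z_k$ be the prime divisors of $B'$ which map into the support of $S$. Let $G'\subset K'^*$ consist of the functions whose divisors are supported on the $Z_j$. Then $O_S^*\subset G'$ and $N_{K'/K}(G')\subset O_S^*$.

The numerically trivial line bundles on $B'$ form a scheme of finite type over a finite field \cite[\S9.6]{Kle}. So a divisor $Z=\sum a_jZ_j$ has a nonzero principal multiple if and only if it is numerically trivial. For $n=1$ this means $\deg Z=0$. For $n\geq2$ and $H$ ample, it means $Z\cdot H^{n-1}=Z^2\cdot H^{n-2}=0$, by the Hodge index theorem \cite[Theorem 9.6.3]{Kle}. Thus it is equivalent to the linear conditions $Z\cdot H^{n-1}=0$ and $Z\cdot Z_j\cdot H^{n-2}=0$ for all $j$. We can therefore compute the rank of $G'$, and find by search that many independent elements of $G'$.

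Let $\eta_1,\ldots,\eta_l$ be their norms. Every $\alpha\in O_S^*$ satisfies $\alpha^N=\prod\eta_j^{a_j}$ for some $N\geq1$. After multiplying $\alpha$ by powers of the $\eta_j$ we have $0\leq a_j<N$, and then $h(\alpha)\leq\sum h(\eta_j)$. So the $S$-units obeying this bound generate $O_S^*$.
\end{proof}

\subsection{}\label{pairs}
By a \emph{pair} $(C,D)$ we mean a regular, projective, geometrically integral curve $C$ over $K$ with a reduced effective divisor $D$, possibly zero. The pair is \emph{smooth} if $C$ is smooth and $D$ is \'etale over $K$. It is \emph{hyperbolic} if it is smooth and $2g-2+\deg D>0$, where $g$ is the genus of $C$. It is \emph{isotrivial} if over $\overline K$ it is isomorphic to a smooth pair defined over a finite field.

\begin{lemma}\label{red}
To prove Theorem \ref{main}, it suffices to determine the set
$$
V=\{P\in(C\setminus D)(K): x_1(P),\ldots,x_r(P)\in R\}
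$$
whenever $(C,D)$ is a pair with $D\neq0$ and the ring $A=\cO(C\setminus D)$ is finite over its subring $K[x_1,\ldots,x_r]$.
\end{lemma}
\begin{proof}
We may treat the irreducible components of $X_{\rm red}$ separately, and those of dimension zero are tested directly. So let $X$ be an integral curve. Write its normalization as $C\setminus D$, with $C$ regular and projective. The normalization map is finite, and is an isomorphism outside a computable finite set. A $K$-point of a regular curve is a smooth point, and an integral curve with a smooth $K$-point is geometrically integral. Hence either $C(K)$ is empty or $(C,D)$ is a pair, and we can test the latter.
\end{proof}

A pair with $D\neq0$ is non-smooth, or hyperbolic, or smooth with $g=0$ and $\deg D\leq2$.

\section{The Case of Genus Zero}\label{zero}
In this section, $R$ is integrally closed, and $(C,D)$, $A$, $x_i$, $V$ are as in Lemma \ref{red}.

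\subsection{Local Conditions}
Let $v$ be a prime divisor of $K$ with uniformizer $\pi$. A \emph{disc} is a set $b+\pi^lO_v$ with $b\in K$ and $l\in\Z$.

\begin{lemma}\label{disc}
\textup{(a)} Let $f_1,\ldots,f_r\in K[T]$. The elements $u$ of a given disc with $v(f_i(u))\geq0$ for all $i$ form a computable finite union of discs.

\textup{(b)} Let $f_1,\ldots,f_r\in K[T,T^{-1}]$ and $k\in\Z$. The elements $u$ with $v(u)=k$ and $v(f_i(u))\geq0$ for all $i$ form a computable finite union of cosets $bU_v^j$.
\end{lemma}
\begin{proof}
(a) Given a disc $b+\pi^lO_v$, put $g_i(T)=f_i(b+\pi^lT)$. If all $g_i$ lie in $O_v[T]$, the whole disc consists of solutions. Otherwise choose $g_i\notin O_v[T]$ and rescale it to a primitive polynomial. At a solution, $T$ reduces to a root in $\kappa_v$ of the reduction of this polynomial. We repeat the procedure on the finitely many corresponding discs with exponent $l+1$.

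After $j$ steps, the nonconstant coefficients of each $g_i$ are divisible by $\pi^j$ times the content of the original $g_i$. For large $j$ they are therefore integral. Then a $g_i\notin O_v[T]$ has a nonzero constant as its rescaled reduction, and the procedure stops.

(b) Choose $N$ with $T^Nf_i\in K[T]$ for all $i$, and apply (a) to the polynomials $\pi^{-Nk}T^Nf_i$ on the disc $\pi^kO_v$. A disc contained in $\pi^kO_v$ meets $\pi^kO_v^*$ in the empty set or in a coset $bU_v^j$.
\end{proof}

\subsection{The Algorithm}

\begin{prop}\label{genus0}
If $(C,D)$ is smooth with $g=0$ and $\deg D\in\{1,2\}$, then $V$ can be determined.
\end{prop}
\begin{proof}
Suppose that $\deg D=1$. Then $A=K[u]$ and $x_i=f_i(u)$, with some $f_i$ nonconstant. We identify a point with its $u$-coordinate. Choose $0\neq c\in R$ such that all $f_i$ have coefficients in $R[1/c]$, and some nonconstant $f_i$ has its leading coefficient in $R[1/c]^*$. Let $\Omega_0$ be the set of $v\in\Omega_R$ with $v(c)>0$.

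At $v\in\Omega_R\setminus\Omega_0$, the conditions $v(f_i(u))\geq0$ together say that $v(u)\geq0$. At $v\in\Omega_0$ they imply a computable lower bound for $v(u)$, so by Lemma \ref{disc} they define a finite union of discs. Fix one such disc, say $v(u-b_v)\geq l_v$, for each $v\in\Omega_0$. The corresponding points of $V$ are the elements of $c^{-N}R$ lying in these discs, for a computable $N$.

Choose $e_v\in K^*$ with $v(e_v)=-l_v$ such that $e_vc^{-N}$ and $e_vb_v$ are integral at all other primes of $\Omega_R$. This is possible because finitely many height one primes other than $v$ have a common element outside $v$. As $R$ is integrally closed, the conditions on $u=c^{-N}y$ become the linear system
$$
e_v(c^{-N}y-b_v)=y_v\qquad(v\in\Omega_0)
$$
in unknowns $y,y_v\in R$. We can decide whether it is solvable. If it is, then it has infinitely many solutions, since $y$ may be changed by any multiple of a high power of $c$.

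Suppose that $\deg D=2$. Let $L$ be the splitting field of $D$, and let $R_L$ be the integral closure of $R$ in $L$. Then $A\otimes_KL=L[u,u^{-1}]$ and $x_i=f_i(u)$ with Laurent polynomials $f_i$. Both $u$ and $u^{-1}$ are integral over $K[x_1,\ldots,x_r]$. Hence $u(V)$ lies in the group $G$ of $S$-units of $L$ for a computable $S$, and Lemma \ref{units} gives generators of $G$.

If $L\neq K$, the nontrivial automorphism $\sigma$ of $L/K$ interchanges the two points of $D$, so that $u\,\sigma(u)=\gamma\in K^*$. The point with coordinate $\alpha\in G$ is then $K$-rational if and only if $\alpha\,\sigma(\alpha)=\gamma$. It remains to impose $w(f_i(\alpha))\geq0$ for all $i$ and all $w\in\Omega_{R_L}$. This is automatic if the generators of $G$ are units at $w$ and the coefficients of the $f_i$ are integral at $w$. At each of the finitely many other $w$, the integral equations for $u^{\pm1}$ bound $w(\alpha)$ on both sides. By Lemma \ref{disc}, the condition at such a $w$ defines a finite union of cosets $bU_w^j$. Now Lemma \ref{rel} exhibits $u(V)$ as an explicit finite union of cosets of subgroups of $G$.
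\end{proof}

\section{The Descent Step}\label{descent}

\subsection{A Bundle of Rank Two}\label{bundle}
Let $(C,D)$ be any pair. Choose a very ample effective divisor $E$ on $C$. If $D\neq0$, take $E=ND$ with $N$ prime to $p$. Let $z_0=1,z_1,\ldots,z_s$ be a basis of $H^0(C,\cO(E))$, and let $C_{(i)}$ be the open set on which $z_i$ generates $\cO(E)$. It is affine, with coordinate ring $K[z_0/z_i,\ldots,z_s/z_i]$. For finite $S\subset\Omega_K$, define
$$
\Sigma=\Sigma(C,D,S)=
\begin{cases}
\{P\in(C\setminus D)(K):z_j(P)\in O_S\text{ for all }j\}&\text{if }D\neq0,\\
C(K)&\text{if }D=0.
\end{cases}
$$
A different choice of $E$ and the $z_j$ gives a set contained in $\Sigma(C,D,S')$ for a computable $S'$. Below, \emph{almost all} means all outside a computable finite set.

The function field $F=K(C)$ is separable over $K$; fix a separating element $\xi$. Let $\delta$ be one of the $\delta_i$, and let $Y$ be an indeterminate. There is a unique derivation
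$$
d:F\longrightarrow F\oplus FY\subset F[Y]
$$
which extends $\delta$ and sends $\xi$ to $Y$. For $\Theta\in F[Y]$ and $P\in C(K)$, we obtain $\Theta\at P\in K$ by evaluating the coefficients of $\Theta$ at $P$ and substituting $\delta(\xi(P))$ for $Y$. This is defined for almost all $P$. For each $f\in F$, differentiating the separable equation of $f$ over $K(\xi)$ shows that
\begin{equation}\label{spec}
(df)\at P=\delta(f(P))\qquad\text{for almost all }P\in C(K).
\end{equation}

Let $\cE_\delta$ be the $\cO_C$-submodule of $F\oplus FY$ whose stalk at a closed point $Q$ is generated by $1$, by the $df$ with $f\in\cO_{C,Q}$, and, if $Q\in D$, by $d\pi/\pi$ for a uniformizer $\pi$ at $Q$. On $C_{(i)}$ it is generated by
\begin{equation}\label{gens}
1,\qquad d(z_j/z_i)\quad(0\leq j\leq s),\qquad\text{and, if }D\neq0,\quad dz_i/z_i.
\end{equation}
Indeed, if $D\neq0$, then on $C_{(i)}$ the function $z_i$ is a unit away from $D$, and has order $-N$, which is prime to $p$, along $D$. Thus $\cE_\delta$ is coherent and torsion-free, hence locally free of rank two. We view $\Sym^m\cE_\delta$ as a subsheaf of $F[Y]$.

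Write $\cE_\delta\cap F=\cO(Z_\delta)$, where $Z_\delta$ is an effective divisor. The $F$-linear map sending $1$ to $0$ and $Y$ to the differential of $\xi$ in $\Omega^1_{F/K}$ sends each $df$ to the differential of $f$. So if $(C,D)$ is smooth and $Z_\delta=0$, there is an exact sequence
\begin{equation}\label{ext}
0\longrightarrow\cO_C\longrightarrow\cE_\delta\longrightarrow\omega_C(D)\longrightarrow0.
\end{equation}

The next two lemmas are proved in Section \ref{key}.

\begin{lemma}\label{height}
If $\Theta$ is a global section of $(\Sym^m\cE_\delta)(-E)$, then $\Theta\at P=0$ for almost all $P\in\Sigma$.
\end{lemma}

\begin{lemma}\label{ample}
Let $C$ be smooth of genus $g$, and let $\cL$ be a line bundle on $C$ with $\deg\cL>0$ and $p\deg\cL>2g-2$. In a non-split extension $0\to\cO_C\to\cE\to\cL\to0$, the bundle $\cE$ is ample.
\end{lemma}

The divisors $Z_\delta$ detect a failure of smoothness.

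\begin{lemma}\label{smooth}
If $Z_{\delta_i}=0$ for all $i$, then $(C,D)$ is smooth.
\end{lemma}
\begin{proof}
Let $Q$ be a closed point and $\cO=\cO_{C,Q}$. By assumption, $\cO\cdot1$ is a direct summand of the stalk of $\cE_{\delta_i}$. Composing $d$ with a projection onto it gives a derivation $\partial_i$ of $\cO$ which extends $\delta_i$, and which preserves the maximal ideal if $Q\in D$.

The $\partial_i$ provide a left inverse of $\Omega^1_{K/\F_p}\otimes_K\cO\to\Omega^1_{\cO/\F_p}$. The target is free of rank $n+1$, because $\cO$ is regular and essentially of finite type over the perfect field $\F_p$. So the cokernel $\Omega^1_{\cO/K}$ is free of rank one, and $C$ is smooth at $Q$. If $Q\in D$, the $\partial_i$ induce derivations of the residue field $\kappa$ of $Q$. Then the differentials of the $t_i$ are independent in the $n$-dimensional space $\Omega^1_{\kappa/\F_p}$. Hence $\Omega^1_{\kappa/K}=0$, and $\kappa/K$ is separable.
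\end{proof}

\begin{lemma}\label{horiz}
Let $(C,D)$ be hyperbolic, and let $\partial$ be a derivation of $\cO_C$ which extends $\delta$ and preserves the ideal of $D$. Then almost all $P\in\Sigma$ satisfy
$$
\delta(z(P))=(\partial z)(P)\qquad\text{for every }z\in K[z_1,\ldots,z_s].
$$
\end{lemma}
\begin{proof}
The substitution $Y\mapsto\partial\xi$ sends $df$ to $\partial f$, so it defines a retraction $\cE_\delta\to\cO_C$. In particular $Z_\delta=0$. By \eqref{ext}, the kernel $\cN$ of the retraction is isomorphic to $\omega_C(D)$, and so has positive degree. For large $m$, the sheaf $\cN^{\otimes m}(-E)$ has a nonzero section, which is of the form $f\cdot(Y-\partial\xi)^m$ with $f\in F^*$. Lemma \ref{height} gives $(Y-\partial\xi)\at P=0$ for almost all $P\in\Sigma$. Each $dz_j-\partial z_j$ is an $F$-multiple of $Y-\partial\xi$. By \eqref{spec}, the assertion holds for the $z_j$, and it follows for all $z$ by the Leibniz rule.
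\end{proof}

\subsection{Descent to $K^p$}
For a pair $(C_1,D_1)$, let $(C_1,D_1)^{(p)}$ be its base change by the $p$-th power map of $K$, and let $\Fr:C_1\to C_1^{(p)}$ be the relative Frobenius morphism.

\begin{prop}\label{step}
Let $(C,D)$ be non-smooth or hyperbolic. There is an algorithm which produces one of the following:
\begin{enumerate}
\item a finite set containing $\Sigma$;
\item a hyperbolic pair $(C_1,D_1)$, an isomorphism $(C,D)\cong(C_1,D_1)^{(p)}$, a finite set $S_1\subset\Omega_K$ and a finite set $\Phi\subset C(K)$, such that
$$\Sigma\subset\Phi\cup\Fr\big(\Sigma(C_1,D_1,S_1)\big).$$
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $Z_\delta\neq0$ for some $\delta=\delta_i$. For large $m$ there is a nonzero section $\Theta\in F$ of $\cO(mZ_\delta-E)\subset(\Sym^m\cE_\delta)(-E)$. This function has finitely many zeros, so Lemma \ref{height} gives (1).

Otherwise the pair is smooth by Lemma \ref{smooth}, hence hyperbolic. Suppose that \eqref{ext} does not split for some $\delta=\delta_i$. Since $p\deg\omega_C(D)>\deg\omega_C(D)\geq2g-2$, Lemma \ref{ample} shows that $\cE_\delta$ is ample. So for some $m$ the sheaf $(\Sym^m\cE_\delta)(-E)$ is generated by global sections $\Theta_1,\ldots,\Theta_k$. In particular $1=\sum_jf_j\Theta_j$ with $f_j\in F$. The $\Theta_j\at P$ can all vanish only at a pole of some $f_j$, and Lemma \ref{height} again gives (1).

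In the remaining case, \eqref{ext} splits for every $\delta_i$. Composing $d$ with a retraction gives a derivation $\partial_i$ of $\cO_C$ which extends $\delta_i$ and preserves the ideal of $D$. The derivations $[\partial_i,\partial_j]$ and $\partial_i^p$ are $K$-linear. They are thus global sections of $\omega_C(D)^{-1}$, and vanish.

We now apply Cartier descent \cite[Theorem 5.1]{Kat}. It states that if a $K$-vector space $M$ carries commuting additive operators $\partial_i$ with $\partial_i(ay)=\delta_i(a)y+a\partial_iy$ and $\partial_i^p=0$, then $M=K\otimes_{K^p}M^\partial$, where $M^\partial$ is the common kernel. The descent is explicit, since
$$
\prod_{i=1}^n\ \sum_{k=0}^{p-1}\frac{(-t_i)^k}{k!}\,\partial_i^k
$$
is a projection of $M$ onto $M^\partial$; see \cite[\S5.2]{Sun} for the use of this operator, when $n=1$, in descending ideals. Applying this to $\cO_C$ and to the ideal of $D$, we get a pair $(C',D')$ over $K^p$ whose base change to $K$ is $(C,D)$. It is again hyperbolic. Transporting it by the isomorphism $K^p\to K$, $a\mapsto a^{1/p}$, gives $(C_1,D_1)$.

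By Lemma \ref{horiz}, for almost all $P\in\Sigma$ the evaluation at $P$ maps $K[z_1,\ldots,z_s]^\partial$ into $K^p$. Such a point comes from $C'(K^p)$, which means that $P=\Fr(P_1)$ with $P_1\in C_1(K)$. If $D\neq0$, the $p$-th power of each coordinate of $P_1$ is the value at $P$ of a fixed element of $K[z_1,\ldots,z_s]$. So these coordinates lie in $O_{S_1}$ for a computable $S_1$. This gives (2).
\end{proof}

\begin{prop}\label{alt}
Let $(C,D)$ be non-smooth or hyperbolic. One can compute either a finite set containing $\Sigma$, or a finite extension $L/K$ together with an $L$-isomorphism from $(C,D)$ to a hyperbolic pair defined over a finite subfield of $L$.
\end{prop}
\begin{proof}
Run two procedures in parallel. The first applies Proposition \ref{step} to $(C,D)$, then to $(C_1,D_1)$, and so on. If it ever reaches the outcome (1), we get a finite set containing $\Sigma$. The second searches for $L$ and the isomorphism.

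Suppose that the first procedure never stops. Then $(C,D)$ is hyperbolic and has a model over $K^{p^m}$ for every $m$. Let $M$ be the coarse moduli scheme over $\F_p$ of smooth curves of genus $g$ with $k=\deg D$ unordered marked points. It is the quotient of the quasi-projective scheme $M_{g,k}$ \cite{Knu} by the symmetric group. In an affine chart of $M$, the coordinates of the point given by $(C,D)$ lie in $\bigcap_mK^{p^m}$, which is a finite field. Hence $(C,D)$ is isotrivial, and the second procedure stops.
\end{proof}

\begin{prop}\label{const}
Let $\F_q$ be the constant field of $K$. Suppose that $(C,D)$ is hyperbolic, and that $C$, $D$, $E$ and the $z_j$ are defined over $\F_q$. Let $\Frob:C(K)\to C(K)$ raise coordinates to the $q$-th power. One can compute a finite set $\Phi$ with $\Sigma=\bigcup_{m\geq0}\Frob^m(\Phi)$.
\end{prop}
\begin{proof}
Each $\delta_i$ extends to a derivation of $\cO_C$ which kills the functions defined over $\F_q$, and which therefore preserves the ideal of $D$. By Lemma \ref{horiz}, for almost all $P\in\Sigma$ the $z_j(P)$ lie in $K^p$. Their $p$-th roots are the coordinates of a point of the corresponding set $\Sigma$ for a conjugate pair, with the same $S$. After $[\F_q:\F_p]$ such steps we return to $(C,D)$. So there is a computable finite set $\Phi\subset\Sigma$ with $\Sigma=\Phi\cup\Frob(\Sigma)$. Add to $\Phi$ the $\F_q$-rational points of $\Sigma$. Any other point has a nonconstant coordinate, so it lies in $\Frob^m(\Sigma)$ for only finitely many $m$. For the largest such $m$, it lies in $\Frob^m(\Phi)$.
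\end{proof}

\subsection{The proofs}
Let $L$ be a finitely generated infinite field containing $\F_q$. A \emph{Frobenius sum} in $L$ is a sequence $s_m=\sum_{i=1}^ka_ib_i^{q^m}$, $m\geq0$, with $a_i,b_i\in L$. We call a set of non-negative integers \emph{effectively periodic} if it is periodic from some point on, with a computable threshold and period. The following lemma is proved in Section \ref{key}.

\begin{lemma}\label{sums}
For a Frobenius sum $s_m$ and a prime divisor $w$ of $L$, the sets $\{m:s_m=0\}$ and $\{m:w(s_m)\geq0\}$ are effectively periodic.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{red} and Proposition \ref{genus0}, we have to determine $V$ when $(C,D)$ is non-smooth or hyperbolic. The $z_j$ satisfy monic equations over $K[x_1,\ldots,x_r]$. Choose $S$ such that $O_S$ contains $R$ and the elements of $K$ occurring in these equations. Then $V\subset\Sigma$. If Proposition \ref{alt} returns a finite set, we test its elements.

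Otherwise $(C,D)$ becomes constant over a finite extension $L$ of $K$, which we may take to be normal. Let $\F_q$ be the constant field of $L$. Proposition \ref{const}, applied over $L$, shows that $V$ is contained in finitely many computable sequences $P_m=\Frob^m(P)$ of $L$-points of $C\setminus D$. Each sequence is constant or injective. So it suffices to show that $\{m:P_m\in V\}$ is effectively periodic.

We have $P_m\in V$ if and only if $z_j(P_m)\in K$ and $x_i(P_m)\in R$ for all $i,j$, where the $z_j$ are the original generators of $A$ over $K$. Any $f\in A$ is an $L$-linear combination of regular functions on $C\setminus D$ defined over $\F_q$. Hence $s_m=f(P_m)$ is a Frobenius sum, say $\sum_ia_ib_i^{q^m}$. It remains to treat the conditions $s_m\in K$ and $s_m\in R$.

Let $L_0$ be the separable closure of $K$ in $L$; it is Galois over $K$. After discarding finitely many $m$ and shifting the index, we may assume that all $b_i$ lie in $L_0$. Choose a basis $e_0=1,e_1,\ldots$ of $L/L_0$ and write $a_i=\sum_la_{il}e_l$. Then $s_m\in K$ if and only if
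$$
\sum_ia_{il}b_i^{q^m}=0\quad(l\geq1),\qquad
\sum_i\sigma(a_{i0})\sigma(b_i)^{q^m}-\sum_ia_{i0}b_i^{q^m}=0\quad(\sigma\in\operatorname{Gal}(L_0/K)).
$$
Let $R_L$ be the integral closure of $R$ in $L$. An element of $K$ lies in $R$ if and only if it is integral at all $w\in\Omega_{R_L}$. For $s_m$, this has to be checked only at the finitely many $w$ which are poles of some $a_i$ or $b_i$. We are left with finitely many conditions, each covered by Lemma \ref{sums}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
A system in two unknowns is identically zero or defines a scheme of dimension at most one. This settles the integrally closed case. Let $R$ have dimension one, with normalization $R'$. Choose $0\neq c\in R$ with $cR'\subset R$. Since $R'/cR'$ is finite, $R$ is a finite union of cosets $\rho+cR'$. The substitutions $x=\rho_1+cx'$, $y=\rho_2+cy'$ lead to finitely many systems over $R'$.
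\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
Apply Proposition \ref{alt} with $D=0$. The hypothesis excludes its second outcome.
\end{proof}

\begin{proof}[Proof of Theorem \ref{undec}]
Put $\Lambda=\F_p[t]$. We first show that, for some fixed $r$, the solvability in $\Lambda$ of equations
\begin{equation}\label{diag}
g_1(y_1)+\cdots+g_{r-1}(y_{r-1})=0,\qquad g_i\in\Lambda[T],
\end{equation}
is undecidable. Call an equation of this shape \emph{diagonal}.

By Demeyer's theorem \cite{Dem}, every recursively enumerable subset of $\Lambda$ is diophantine. Apply it to a non-recursive one, and introduce new unknowns for intermediate results. We get a fixed system, depending on a parameter in $\Lambda$, whose solvability is undecidable and whose equations are linear or of the form $y''=yy'$. The last equation is equivalent to $y''^p=y^pz$ with $z=y'^p$. Moreover,
$$
(t^p-t)y^pz=(ty+z)^{p+1}-t(y+z)^{p+1}-(t^{p+1}-t)y^{p+1}-(1-t)z^{p+1}.
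$$
With further unknowns for $z$, $ty+z$ and $y+z$, the system thus consists of diagonal equations $H_0=\cdots=H_l=0$. If $p^e>l$, it is equivalent to $\sum_jt^jH_j^{p^e}=0$, which is again diagonal. This proves the claim.

Choose distinct $a_1,\ldots,a_r\in\Lambda$. In $\Lambda[s]$, put $\pi=\prod_i(s-a_i)$ and $e_i=\pi/(s-a_i)$, and let $\lambda_i=e_i(a_i)\neq0$. Define
$$
M=\Big\{\sum_{i=1}^ry_ie_i:\ y_i\in\Lambda,\ \sum_{i=1}^ry_i=0\Big\}+\pi\Lambda[s],\qquad R=\Lambda+\pi M.
$$
Since $(\pi M)^2\subset\pi^2\Lambda[s]\subset\pi M$, the set $R$ is a ring. It contains $\Lambda[\pi^2]$, over which $\Lambda[s]$ is finite, so it is finitely generated.

Given \eqref{diag}, put $g_r=0$. Choose $0\neq c\in\Lambda$ with $c\,g_i(T/\lambda_i)\in\Lambda[T]$ for all $i$, and $N\geq3$ with $N\geq\deg g_i+2$ for all $i$. Set
$$
G(T)=\pi T^N+\sum_{i=1}^re_i\,c\,g_i(T/\lambda_i)\in\Lambda[s][T].
$$
The equation
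\begin{equation}\label{plane}
\pi^Ny=\pi^{N+1}G(x/\pi)
\end{equation}
has its coefficients in $\pi^2\Lambda[s]\subset R$. It is solvable in $R$ if and only if $\pi G(x/\pi)\in R$ for some $x\in R$.

Write $x=a+\pi w$ with $a\in\Lambda$ and $w\in M$. If $a\neq0$, then $x/\pi$ has a simple pole at $s=a_1$, so $\pi G(x/\pi)$ has a pole of order $N-2$ there and is not in $R$. Let $a=0$ and $w\equiv\sum y_ie_i\pmod\pi$. Then $w(a_i)=\lambda_iy_i$. As $(s-a_i)e_i=\pi$, we get
$$
G(w)\equiv\sum_{i=1}^rc\,g_i(y_i)\,e_i\pmod{\pi\Lambda[s]}.
$$
The $e_i$ are linearly independent over $\Lambda$ modulo $\pi$, and $R\cap\pi\Lambda[s]=\pi M$. So $\pi G(w)\in R$ if and only if $\sum_ig_i(y_i)=0$. The constraint $\sum_iy_i=0$ merely determines $y_r$. Hence \eqref{plane} is solvable in $R$ if and only if \eqref{diag} is solvable in $\Lambda$.
\end{proof}

\section{The proofs of the three postponed lemmas}\label{key}

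\subsection{The proof of Lemma \ref{height}}
On $C_{(i)}$ the sheaf $\cO(-E)$ is generated by $1/z_i$, so $z_i\Theta$ is a section of $\Sym^m\cE_\delta$ over this affine set. By \eqref{gens}, we can find polynomials $G_0,\ldots,G_s$ with coefficients in $K$ such that
$$
z_i\Theta=G_i\big((z_j/z_i)_j,\ (d(z_j/z_i))_j,\ dz_i/z_i\big),
$$
where the last argument is absent if $D=0$. Put $\alpha_j=z_j(P)$. By \eqref{spec}, almost all $P\in\Sigma$ satisfy
\begin{equation}\label{cert}
\alpha_i\,\Theta\at P=G_i\big((\alpha_j/\alpha_i)_j,\ (\delta(\alpha_j/\alpha_i))_j,\ \delta\alpha_i/\alpha_i\big)\qquad(0\leq i\leq s).
\end{equation}

Fix such a point $P$ and a place $v\in\Omega_K$, and choose $i$ with $|\alpha_i|_v$ maximal. If $D\neq0$ and $v\notin S$, we can and do choose $i=0$. By Lemma \ref{der}, the arguments $\alpha_j/\alpha_i$ and $\delta(\alpha_j/\alpha_i)$ have absolute value at most $c_v$. The last argument, when present, is zero for $v\notin S$, and has absolute value at most $c_ve^{\deg v}$ for $v\in S$. Therefore \eqref{cert} gives
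$$
|\Theta\at P|_v\cdot\max_j|\alpha_j|_v\leq c'_v.
$$
Here the $c'_v\geq1$ are computable and independent of $P$. We may take $c'_v=1$ whenever $v\notin S$, $c_v=1$ and the coefficients of all $G_i$ lie in $O_v$.

If $\Theta\at P\neq0$, the product formula and $\alpha_0=1$ yield $h(\alpha_j)\leq\sum_v\log c'_v$ for all $j$. The points obeying this bound form a computable finite set.\qed

\subsection{The proof of Lemma \ref{ample}}
Criteria of this kind are well known (compare \cite{Szp,MD}); we include the argument for completeness. Ampleness and non-splitting are unaffected by extension of the ground field, so we work over $\overline K$.

We first show that the extension remains non-split after pull-back by any finite morphism $\psi:\Gamma\to C$ of smooth projective curves. Let $\varphi$ be the absolute Frobenius morphism of $C$. The cokernel of $\cO_C\to\varphi_*\cO_C$ embeds in $\varphi_*\omega_C$. Hence the kernel of
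$$
\varphi^*:H^1(C,\cL^{-1})\longrightarrow H^1(C,\cL^{-p})
$$
is a subquotient of $H^0(C,\omega_C\otimes\cL^{-p})$, which is zero. The same holds with $\cL^{p^k}$ in place of $\cL$. Since $\psi$ is a separable morphism followed by a power of Frobenius, we are reduced to the case where $\psi$ is separable, and then to the case where it is Galois. A splitting on $\Gamma$ would be unique, because $\operatorname{Hom}(\psi^*\cL,\cO_\Gamma)=0$. It would thus be Galois invariant and descend to $C$, a contradiction.

Now apply the Nakai--Moishezon criterion to $\cO(1)$ on the surface $\PP(\cE)$ of invertible quotients of $\cE$. Its self-intersection is $\deg\cL>0$, and it has degree one on the fibres. The normalization of any other integral curve gives a finite morphism $\psi:\Gamma\to C$ and an invertible quotient $\cN$ of $\psi^*\cE$, and we need $\deg\cN>0$. If the composite $\cO_\Gamma\to\cN$ is zero, then $\cN\cong\psi^*\cL$. If it is not zero, then $\deg\cN\geq0$, with equality only if the composite is an isomorphism. That would split the pulled-back extension, so it does not occur.\qed

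\subsection{The proof of Lemma \ref{sums}}
Choose $e$ such that $\F_{q^e}$ contains the constant field of $\kappa_w$. Replace $L$ by $L\F_{q^e}$, extend $w$, and treat the residue classes of $m$ modulo $e$ separately. In this way we may assume that the constant field of $\kappa_w$ is $\F_q$.

A uniformizer identifies the graded ring of $L$ for $w$ with $\kappa_w[T,T^{-1}]$. Let $k=\kappa_w(T)$, and write $\ini(a)\in k$ for the initial form of $a\in L^*$. Elements of $\F_q$ are fixed by the $q^m$-th power map. So we may replace the $a_i$ by any basis of their $\F_q$-span, at the cost of replacing the $b_i$ by $\F_q$-linear combinations. Choose a basis adapted to the filtration by $w$. Then the $\ini(a_i)$ are linearly independent over $\F_q$.

We claim that they are linearly independent over $k^{q^{m_0}}$ for some $m_0$. Their rank over $k^{q^m}$ is non-decreasing in $m$, so it is constant for $m\geq m_0$, say. A subfamily which is a basis of their span over $k^{q^{m_0}}$ is then a basis of their span over $k^{q^m}$ for every $m\geq m_0$. By uniqueness, the coefficients expressing the other $\ini(a_i)$ in this subfamily lie in $\bigcap_mk^{q^m}=\F_q$. Hence there are no others, which proves the claim. Linear independence over $k^{q^m}$ can be tested by expanding in a $p$-basis of $k$, so we can find $m_0$.

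For $m\geq m_0$, the initial forms $\ini(a_i)\ini(b_i)^{q^m}$ of the nonzero terms of $s_m$ cannot cancel. Therefore
$$
w(s_m)=\min_i\big(w(a_i)+q^mw(b_i)\big)\qquad(m\geq m_0),
$$
with $w(0)=\infty$. For such $m$ we have $s_m=0$ if and only if all $b_i$ vanish. The truth of $w(s_m)\geq0$ is likewise independent of $m$ once $m\geq m_0$ and $q^m>\max_i|w(a_i)|$.\qed

\end{document}
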